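\documentclass[11pt,a4paper,leqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsfonts}
\usepackage{palatino}
\usepackage{esint}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\calB}{\mathcal{B}}
\newcommand{\calD}{\mathcal{D}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\calS}{\mathcal{S}}
\newcommand{\ud}{\,\mathrm{d}}
\newcommand{\bmo}{\operatorname{bmo}}
\newcommand{\BMO}{\operatorname{BMO}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\Dini}{\operatorname{Dini}}
\newcommand{\ave}[1]{\langle #1\rangle}
\newcommand{\eps}{\varepsilon}

\numberwithin{equation}{section}
\swapnumbers
\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[equation]{Remark}

\title[Bloom type inequalities from one-weight estimates]{Bloom type inequalities in product spaces: equivalence with one-weight and matrix-weighted estimates}
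\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{42B20, 42B25}
\keywords{Iterated commutators, Bloom's inequality, matrix weights, multi-parameter analysis}

\begin{document}

\begin{abstract}
We characterise the $L^p$ bounded linear operators $T$ that satisfy the bi-parameter Bloom type inequality
$$
\| [b_k,\cdots[b_2, [b_1, T]]\cdots]\|_{L^p(\mu) \to L^p(\lambda)} \lesssim_{[\mu]_{A_p}, [\lambda]_{A_p}} \prod_{i=1}^k\|b_i\|_{\bmo(\nu^{\theta_i})},
$$
where $\mu,\lambda\in A_p$, $\nu=\mu^{1/p}\lambda^{-1/p}$, $\theta_i\in[0,1]$ and $\sum_i\theta_i=1$. They are exactly the operators that satisfy the one-weight estimates on $L^p(w)$, $w\in A_p$. No kernel, representation theorem or sparse bound is assumed. We also prove that the same scalar estimates imply the matrix-weighted estimates in every dimension, and Bloom's inequality with two matrix weights and a matrix symbol. The results hold with any number of parameters and for Zygmund dilations.
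\end{abstract}

\maketitle

\section{Introduction}
Li, Martikainen and Vuorinen \cite{LMV} proved a Bloom type inequality for the iterated commutators of bi-parameter singular integrals. Their proof represents the operator by dyadic model operators \cite{Ma} and studies the commutators of each type of model operator. In this paper we show that the inequality does not depend on this structure. For an arbitrary linear operator it follows from the one-weight estimates, and for $L^p$ bounded operators it is equivalent to them. We then show that the one-weight estimates even imply the full matrix-weighted theory.

Let $p\in(1,\infty)$, $\mu,\lambda\in A_p$ and $\nu=\mu^{1/p}\lambda^{-1/p}$. The problem is to control $[b,T]f=bTf-T(bf)$ from $L^p(\mu)$ to $L^p(\lambda)$ by the mean oscillation of $b$ relative to $\nu$. In one parameter this was done by Bloom \cite{Bl} for the Hilbert transform and by Holmes--Lacey--Wick \cite{HLW} for Calder\'on--Zygmund operators. Lerner--Ombrosi--Rivera-R\'ios \cite{LOR2} treated commutators of order $k$ with $b\in\BMO(\nu^{1/k})$.

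In the bi-parameter setting the first order case is due to Holmes--Petermichl--Wick \cite{HPW} and the iterated case is in \cite{LMV}. Airta \cite{Ai} extended these to any number of parameters. Airta--Martikainen--Vuorinen \cite{AMV} lowered the kernel regularity to Dini type conditions, but there the required regularity grows with the order of the commutator. Matrix-weighted estimates for bi-parameter singular integrals were proved by Domelevo--Kakaroumpas--Petermichl--Soler i Gibert \cite{DKPS} and Vuorinen \cite{Vu}, and the related commutator estimates by Kakaroumpas--Soler i Gibert \cite{KS}. All of these results concern operators with a dyadic representation.

When $\mu=\lambda$ no structure is needed: the Cauchy integral trick of Coifman--Rochberg--Weiss \cite{CRW} turns weighted estimates for $T$ into weighted estimates for its commutators, see \cite{BMMST, CPP}. With two weights the trick has been used to add further commutators with unweighted BMO symbols to a known Bloom type inequality \cite{Hy}. Two general results are closer to ours. Isralowitz--Pott--Treil \cite{IPT} derived Bloom's inequality for any linear operator that satisfies \emph{matrix}-weighted estimates. Recently Laukkarinen--Lorist \cite{LL} proved that sparse domination implies convex body domination. They point out, as a consequence, that for the basis of \emph{cubes} scalar weighted estimates imply matrix-weighted and Bloom type estimates. That argument goes through sparse domination, which fails in the bi-parameter setting already for the strong maximal function \cite{BCOR}.

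Our arguments work in the range of the symbol, or of the matrix weight, rather than in the underlying space. For a real symbol we write $[b,T]=\int_\R[1_{\{b>t\}},T]\ud t$ and estimate each integrand with its own scalar $A_p$ weight. This weight is given by an explicit formula in $\mu$, $\lambda$ and $b-t$. For a matrix weight we cut the function into pieces on which the weight is almost constant. The number of relevant pieces grows polynomially in the ratio of the weights, and this allows us to sum them using scalar estimates in $L^q$ with $q$ close to $1$.

In the following statement all weight classes and little BMO spaces are formed with a basis $\calB$ of rectangles. The definitions are in Section \ref{sec:def}. The reader may think of the bi-parameter rectangles of $\R^n\times\R^m$. The multi-parameter rectangles and the Zygmund rectangles are also divisible Muckenhoupt bases. Our main theorem is the following.

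\begin{thm}\label{thm:main}
Let $\calB$ be a divisible Muckenhoupt basis in $\R^N$, let $p\in(1,\infty)$, and let $T$ be a bounded linear operator on $L^p(\R^N)$. The following are equivalent.
\begin{enumerate}
\item There is an increasing function $\phi$ such that for all $w\in A_p$ we have
$$\|T\|_{L^p(w)\to L^p(w)}\le\phi([w]_{A_p}).$$
\item For all $\mu,\lambda\in A_p$ and $b\in\bmo(\nu)$, where $\nu=\mu^{1/p}\lambda^{-1/p}$, we have
$$\|[b,T]\|_{L^p(\mu)\to L^p(\lambda)}\lesssim_{[\mu]_{A_p},[\lambda]_{A_p}}\|b\|_{\bmo(\nu)}.$$
\item For all $\mu,\lambda\in A_p$, $k\ge1$ and $\theta_i\in[0,1]$ with $\sum_{i=1}^k\theta_i=1$ we have
$$\|[b_k,\cdots[b_2,[b_1,T]]\cdots]\|_{L^p(\mu)\to L^p(\lambda)}\lesssim_{[\mu]_{A_p},[\lambda]_{A_p}}\prod_{i=1}^k\|b_i\|_{\bmo(\nu^{\theta_i})}.$$
\item For all $d\ge1$ and all $d\times d$ matrix weights $W\in A_p$ we have
$$\|T\|_{L^p(W)\to L^p(W)}\lesssim_{[W]_{A_p}}1.$$
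\item For all $d\ge1$, all $d\times d$ matrix weights $U,W\in A_p$ and all $d\times d$ matrix symbols $B$ we have
$$\|[B,T]\|_{L^p(U)\to L^p(W)}\lesssim_{[U]_{A_p},[W]_{A_p}}\|B\|_{\bmo(U,W)}.$$
\end{enumerate}
The equivalence of (1), (2) and (3) holds for every divisible basis. If (1) holds and $\Lambda=\max([\mu]_{A_p},[\lambda]_{A_p})$, then the constant in (3) is at most
\begin{equation}\label{eq:const}
C\Lambda^{2k\max(1,\frac1{p-1})}\phi(C\Lambda),\qquad C=C(k,p,\calB).
\end{equation}
\end{thm}

Known one-weight estimates now give the following.

\begin{cor}\label{cor:main}
The conclusions (2)--(5) hold for all $p\in(1,\infty)$ if $T$ is
\begin{enumerate}
\item[(a)] a bi-parameter Calder\'on--Zygmund operator with $\Dini_{1/2}$ moduli of continuity in the sense of \cite{AMV}, with the bi-parameter basis;
\item[(b)] a Marcinkiewicz multiplier on $\R\times\R$ as in \cite{Ku}, with the bi-parameter basis;
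\item[(c)] a singular integral of Zygmund type with $\theta=1$ in the sense of \cite{HLMV}, with the basis of Zygmund rectangles.
\end{enumerate}
\end{cor}

Indeed, (1) is proved in the cited papers. In case (a) the Bloom type inequality of \cite{AMV} requires $\Dini_{3/2}$ for $k=1$ and $\Dini_{k+1}$ for $k\ge2$, or $\Dini_{k/2+1}$ in the paraproduct free case. Here $\Dini_{1/2}$ suffices for every $k$. In case (b) no kernel regularity is available at all.

\begin{rem}
We prove (3) in a more general form in Theorem \ref{thm:iter}. There the weights $\nu^{\theta_i}$ are replaced by unrelated weights $\nu_i$, and $T$ may satisfy only limited range weighted estimates.

In the implications starting from (1) the constants depend on $T$ only through $\phi$. Thus, if $\sup_\alpha|T_\alpha f|$ satisfies (1) for a countable family of linear operators, we may apply the theorem to $f\mapsto T_{\alpha(x)}f(x)$ and get the maximal versions of (2)--(5).

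We do not claim that \eqref{eq:const} is sharp. For $\mu=\lambda$ the Cauchy integral trick gives $k$ in place of $2k$, see \cite{CPP}. In (4) and (5) we do not track the dependence on the weights.
\end{rem}

Appendix \ref{app} may be of separate interest. It shows by a short argument that the matrix-weighted maximal function of Christ and Goldberg \cite{CG, Go} is bounded for every divisible Muckenhoupt basis. The bi-parameter case is due to Vuorinen \cite{Vu}, with a different proof.

\section{Definitions and preliminaries}\label{sec:def}
\subsection{Basic notation}
The notation $A\lesssim B$ means $A\le CB$, where $C$ may depend on the basis, the exponents, the order of the commutator, the size of the matrices and the operator $T$. With a subscript, as in $\lesssim_{[w]_{A_p}}$, the constant may also be an increasing function of the indicated quantities. We write
$$
\ave{f}_R=\fint_Rf=\frac1{|R|}\int_Rf,\qquad \ave{f}_{q,R}=\ave{|f|^q}_R^{1/q}\quad(0<q<\infty),\qquad \ave{f,g}=\int fg.
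$$
The unweighted $L^p$ norm is $\|\cdot\|_p$, and $L^\infty_c$ is the space of bounded functions with compact support. On $\C^d$ we use the Euclidean norm $|\cdot|$, and on matrices the operator norm $\|\cdot\|$. Operators act on $\C^d$-valued functions componentwise.

\subsection{Bases of rectangles}
A family $\calB$ of open rectangles in $\R^N$ is a \emph{divisible basis} if it has the following two properties. First, every bounded set is contained in a member of $\calB$. Second, there is an integer $n_0\ge1$ such that every $R\in\calB$ is, up to a null set, a disjoint union of $2^{n_0}$ members of $\calB$, each of measure $2^{-n_0}|R|$ and diameter at most $\operatorname{diam}(R)/2$.

Cubes, and products $I_1\times\cdots\times I_l$ of cubes $I_i\subset\R^{n_i}$, form divisible bases with $n_0=N$. The Zygmund rectangles $I_1\times I_2\times I_3\subset\R^3$, $|I_3|=|I_1||I_2|$, form a divisible basis with $n_0=4$: cut $I_1$ and $I_2$ in two and $I_3$ in four. From now on $\calB$ is a fixed divisible basis, and $R$ always denotes a member of $\calB$.

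Dividing $R$ repeatedly gives a tree $\calD(R)\subset\calB$. As the diameters tend to zero, the probability space $(R,\mathrm dx/|R|)$ with the tree $\calD(R)$ is isomorphic, modulo null sets, to the unit cube of $\R^{n_0}$ with its dyadic subcubes. Local dyadic results can therefore be used on $R$.

\subsection{Weights}
A weight is a measurable function that is positive and finite almost everywhere. For $q\in(1,\infty)$ we set
$$
[w]_{A_q}=\sup_R\,\ave{w}_R\ave{w^{1-q'}}_R^{q-1},
$$
and $w\in A_q$ if this is finite. It will be convenient to treat weights as multipliers. For $r,s\in(1,\infty)$ define
$$
[w]_{r,s}=\sup_R\,\ave{w}_{r,R}\ave{w^{-1}}_{s,R}\ge1.
$$
Then $[w]_{p,p'}^p=[w^p]_{A_p}$, and more generally $[w]_{r,s}^r=[w^r]_{A_{1+r/s}}$. H\"older's inequality gives
\begin{equation}\label{eq:geom}
[w_1^\theta w_2^{1-\theta}]_{r,s}\le[w_1]_{r,s}^\theta[w_2]_{r,s}^{1-\theta},\qquad\theta\in[0,1].
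\end{equation}

A matrix weight $W$ is a measurable function whose values are positive definite $d\times d$ matrices, and $\|f\|_{L^p(W)}=\|W^{1/p}f\|_p$. For a measurable $V\colon\R^N\to\GL_d(\C)$ let
$$
[V]_p=\sup_R\Big(\fint_R\Big(\fint_R\|V(x)V(y)^{-1}\|^{p'}\ud y\Big)^{p/p'}\ud x\Big)^{1/p}.
$$
We set $[W]_{A_p}=[W^{1/p}]_p^p$, and $W\in A_p$ if this is finite. By the polar decomposition, (4) of Theorem \ref{thm:main} says the same as $\|VTf\|_p\lesssim_{[V]_p}\|Vf\|_p$ for all such $V$.

\subsection{Maximal functions and standard estimates}
Let $Mf=\sup_R1_R\ave{|f|}_R$. Since the rectangles are open, this and the similar suprema below can be taken over a countable dense subfamily of $\calB$, so they are measurable. We call $\calB$ a \emph{Muckenhoupt basis} if
$$
\|M\|_{L^q(w)\to L^q(w)}\lesssim_{[w]_{A_q}}1,\qquad q\in(1,\infty),\ w\in A_q.
$$
For products of cubes this follows by iterating the one-parameter result. For the Zygmund rectangles see \cite{FP}. We use this property only for the matrix-weighted results.

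Let $[w]_{A_1}$ be the best constant in $Mw\le Cw$ a.e. It is immediate from the definitions that
\begin{equation}\label{eq:factor}
[\alpha\beta^{1-q}]_{A_q}\le[\alpha]_{A_1}[\beta]_{A_1}^{q-1}.
\end{equation}

We need three known dyadic facts, transferred to $\calD(R)$ as explained above. A family $\calS\subset\calD(R)$ is called sparse if there are disjoint sets $E_Q\subset Q$, $Q\in\calS$, with $|E_Q|\gtrsim|Q|$.

\begin{lem}\label{lem:standard}
Let $q\in(1,\infty)$, $\omega\in A_q$ and $R\in\calB$.
\begin{enumerate}
\item[(i)] There is $c>0$, depending only on $n_0$ and $q$, such that $\ave{\omega}_{1+\eps,R}\le2\ave{\omega}_R$ for $0<\eps\le c/[\omega]_{A_q}$.
\item[(ii)] For $b\in L^1(R)$ there is a sparse family $\calS\subset\calD(R)$ such that a.e. on $R$
$$|b-\ave b_R|\lesssim\sum_{Q\in\calS}\ave{|b-\ave b_Q|}_Q1_Q.$$
\item[(iii)] For a sparse family $\calS\subset\calD(R)$ we have
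$$\Big\|\sum_{Q\in\calS}\ave{|f|}_Q1_Q\Big\|_{L^q(\omega)}\lesssim[\omega]_{A_q}^{\max(1,\frac1{q-1})}\|1_Rf\|_{L^q(\omega)}.$$
\end{enumerate}
\end{lem}
See \cite{HPR} for (i), \cite[Lemma 5.1]{LOR} for (ii) and \cite{CMP} for (iii).

Until the end of Section \ref{sec:iter} we fix exponents
$$
1<p<\infty,\qquad p\le r<\infty,\qquad p'\le s<\infty,\qquad a:=\max(r,s),
$$
and abbreviate $[w]=[w]_{r,s}$. Notice that $r'\le s$ and $s'\le r$. Theorem \ref{thm:main} only needs $(r,s)=(p,p')$. Applying (i) to $w^r$ and $w^{-s}$ we find $c_1\in(0,1]$ such that if $[w]\le K$ and $\eps=c_1K^{-a}$, then for all $R$
\begin{equation}\label{eq:RH}
\ave{w}_{r(1+\eps),R}\le2\ave{w}_{r,R},\qquad\ave{w^{-1}}_{s(1+\eps),R}\le2\ave{w^{-1}}_{s,R}.
\end{equation}

\subsection{BMO spaces}
For a locally integrable weight $\nu$ and a locally integrable function $b$ let
$$
\|b\|_{\bmo(\nu)}=\sup_R\frac{\ave{|b-\ave b_R|}_R}{\ave\nu_R}.
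$$
For matrix weights $U,W$ and a matrix function $B$ we follow \cite{IPT} and set
$$
\|B\|_{\bmo(U,W)}=\sup_R\Big(\fint_R\Big(\fint_R\|W(x)^{1/p}(B(x)-B(y))U(y)^{-1/p}\|^{p'}\ud y\Big)^{p/p'}\ud x\Big)^{1/p}.
$$
The following two-weight John--Nirenberg inequality is known in several forms, see e.g. \cite{HLW,HPW}. We include the proof for the sake of the constant.

\begin{lem}\label{lem:JN}
Let $[u],[v]\le K$ and $\nu=u/v$. There is $C_1=C_1(r,s,n_0)$ such that for all $R$
\begin{align*}
\ave{v(b-\ave b_R)}_{r,R}&\le C_1K^a\|b\|_{\bmo(\nu)}\ave u_{r,R},\\
\ave{u^{-1}(b-\ave b_R)}_{s,R}&\le C_1K^a\|b\|_{\bmo(\nu)}\ave{v^{-1}}_{s,R}.
\end{align*}
\end{lem}
\begin{proof}
The weight $\nu$ is locally integrable by H\"older's inequality. By Lemma \ref{lem:standard}(ii) we have $|b-\ave b_R|\lesssim\|b\|_{\bmo(\nu)}\sum_{Q\in\calS}\ave\nu_Q1_Q$ on $R$. Since $r'\le s$, we have $[v^r]_{A_r}\le K^r$. Now Lemma \ref{lem:standard}(iii) with $q=r$, $\omega=v^r$ and $f=\nu$ gives the first estimate, because $v\nu=u$ and $\max(r,r')\le a$. For the second estimate use $q=s$, $\omega=u^{-s}$ and $u^{-1}\nu=v^{-1}$.
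\end{proof}

\subsection{Commutators}
Let $T$ be bounded on $L^p$ and let $b_1,\dots,b_k$ be given. Let $\calF$ consist of those $f\in L^\infty_c$ for which every $b_i$ is bounded on $\{f\ne0\}$. This class is dense in the weighted spaces in Theorem \ref{thm:main}, and it is preserved by multiplication with indicators and with the $b_i$. If $S$ is $T$ or an iterated commutator of $T$ with some of the $b_i$, then $Sf$ is a well-defined measurable function for $f\in\calF$. Moreover, if $1_E\in\calF$, then $(f,g)\mapsto\ave{Sf,g}$ extends to a bounded form on $L^p(E)\times L^{p'}(E)$.

The norm of a commutator means the best constant on $\calF$, and the norm of $T$ means the best constant on $L^\infty_c$. Matrix symbols are treated in the same way.

\section{Level set expansions of commutators}\label{sec:level}
In this section $b$ is one of the symbols, assumed to be real-valued, and $S$ is $T$ or an iterated commutator of $T$. The first lemma is the layer cake formula.

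\begin{lem}\label{lem:layer}
For $f,g\in\calF$ we have
$$
\ave{[b,S]f,g}=\int_\R\Big(\ave{S(1_{\{b\le t\}}f),1_{\{b>t\}}g}-\ave{S(1_{\{b>t\}}f),1_{\{b\le t\}}g}\Big)\ud t.
$$
\end{lem}
\begin{proof}
Choose $L$ so that $|b|<L$ on $E=\{f\ne0\}\cup\{g\ne0\}$. Then $(b+L)f=\int_{-L}^L1_{\{b>t\}}f\ud t$ as a Bochner integral in $L^p(E)$, and similarly for $g$ in $L^{p'}(E)$. As $[b,S]=[b+L,S]$, we get
$$
\ave{[b,S]f,g}=\int_{-L}^L\Big(\ave{Sf,1_{\{b>t\}}g}-\ave{S(1_{\{b>t\}}f),g}\Big)\ud t.
$$
Subtract $\ave{S(1_{\{b>t\}}f),1_{\{b>t\}}g}$ from both terms. The resulting integrand vanishes for $|t|\ge L$.
\end{proof}

\subsubsection*{Weights adapted to the level sets}
Given a weight $\nu$, $\delta>0$ and $t\in\R$, define
\begin{equation}\label{eq:Omega}
\Omega^b_t=\nu^{1/p'}\Big(1+\frac{(b-t)_+}\nu\Big)^{1/p'+\delta}\Big(1+\frac{(t-b)_+}\nu\Big)^{-1/p-\delta}.
\end{equation}
Only one of the last two factors differs from $1$ at any given point. Direct integration gives, at almost every $x$,
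\begin{equation}\label{eq:integrals}
\int_{b(x)}^\infty\Omega^b_t(x)^p\ud t=\frac{\nu(x)^p}{p\delta},\qquad\int_{-\infty}^{b(x)}\Omega_t^b(x)^{-p'}\ud t=\frac1{p'\delta}.
\end{equation}

The next lemma is the key point. The function $w_1$ in its proof is comparable to the length of a column of the triangular matrix weight used in \cite{IPT}.

\begin{lem}\label{lem:Omega}
There is $c_0=c_0(r,s,n_0)>0$ with the following property. Let $K\ge1$, $\delta=c_0K^{-a}$ and $\|b\|_{\bmo(\nu)}\le\delta$. Then every weight $v$ with $[v],[v\nu]\le K$ satisfies
$$
[v\Omega_t^b]\le48K,\qquad t\in\R.
$$
\end{lem}
\begin{proof}
Let $u=v\nu$ and $c_0=\min(1/C_1,4^{-a}c_1/(8a))$. By Lemma \ref{lem:JN} we have for all $R$ that
\begin{equation}\label{eq:JNnorm}
\ave{v(b-\ave b_R)}_{r,R}\le\ave u_{r,R},\qquad\ave{u^{-1}(b-\ave b_R)}_{s,R}\le\ave{v^{-1}}_{s,R}.
\end{equation}
Fix $t$ and define
$$
w_1=u+v(b-t)_+,\qquad w_2=\big(v^{-1}+u^{-1}(t-b)_+\big)^{-1}.
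$$
We first show that $[w_1],[w_2]\le4K$. Fix $R$, and let $h=(b-t)_+$ and $\gamma=(\ave b_R-t)_+$, so that $|h-\gamma|\le|b-\ave b_R|$. We have the pointwise estimates
$$
w_1\le u+v|b-\ave b_R|+\gamma v,\qquad\frac1{w_1}\le\frac1u,\qquad\frac\gamma{w_1}\le\frac{h+|b-\ave b_R|}{u+vh}\le\frac1v+\frac{|b-\ave b_R|}u.
$$
Together with \eqref{eq:JNnorm} they give
\begin{align*}
\ave{w_1}_{r,R}\ave{w_1^{-1}}_{s,R}&\le\big(2\ave u_{r,R}+\gamma\ave v_{r,R}\big)\ave{w_1^{-1}}_{s,R}\\
&\le2\ave u_{r,R}\ave{u^{-1}}_{s,R}+2\ave v_{r,R}\ave{v^{-1}}_{s,R}\le4K.
\end{align*}
The substitution $(u,v,r,s,b,t)\mapsto(v^{-1},u^{-1},s,r,-b,-t)$ interchanges the two estimates in \eqref{eq:JNnorm} and turns $w_1$ into $w_2^{-1}$. Hence also $[w_2]\le4K$.

Since $w_1/u=1+(b-t)_+/\nu$ and $v/w_2=1+(t-b)_+/\nu$, we have
$$
v\Omega^b_t=wz^\delta,\qquad\text{where }\ w=w_1^{1/p'}w_2^{1/p}\ \text{ and }\ z=\frac{w_1w_2}{uv}.
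$$
By \eqref{eq:geom} we have $[w]\le4K$, so \eqref{eq:RH} holds for $w$ with $\eps=c_1(4K)^{-a}$. H\"older's inequality with four factors gives
$$
\ave z_{1/4,R}\ave{z^{-1}}_{1/4,R}\le[w_1][w_2][u][v]\le(2K)^4.
$$
As $\delta\le\eps/(8a)$, we have $\delta r(1+\eps)/\eps\le1/4$, and so
$$
\ave{wz^\delta}_{r,R}\le\ave w_{r(1+\eps),R}\ave{z^\delta}_{r(1+\eps)/\eps,R}\le2\ave w_{r,R}\ave z_{1/4,R}^\delta.
$$
In the same way $\ave{w^{-1}z^{-\delta}}_{s,R}\le2\ave{w^{-1}}_{s,R}\ave{z^{-1}}_{1/4,R}^\delta$. Therefore $[wz^\delta]\le16K(2K)^{4\delta}$. Finally, $4\delta\le1/K$ and $(2K)^{1/K}\le3$.
\end{proof}

\section{First order commutator}\label{sec:first}
We state the basic estimate in a form that can be iterated. For the first order commutator one takes $S=T$ and $\eta=1$.

\begin{prop}\label{prop:step}
Let $b$ and $S$ be as in Section \ref{sec:level}, let $v,\nu,\eta$ be weights and let $\delta>0$. Suppose that
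\begin{equation}\label{eq:stephyp}
\|v\Omega Sf\|_p\le\Gamma\|v\Omega\eta f\|_p,\qquad f\in\calF,
\end{equation}
whenever $\Omega=\Omega_t^b$ or $\Omega=\Omega_t^{-b}$ for some $t\in\R$. Then
$$
\|v[b,S]f\|_p\le2\Gamma\delta^{-1}\|v\eta\nu f\|_p,\qquad f\in\calF.
$$
\end{prop}
\begin{proof}
Let $f,g\in\calF$. We estimate the first term in Lemma \ref{lem:layer} by using \eqref{eq:stephyp} with $\Omega^b_t$ for each $t$. Then we use H\"older's inequality in $t$, Fubini's theorem and \eqref{eq:integrals}:
\begin{align*}
\int_\R&|\ave{S(1_{\{b\le t\}}f),1_{\{b>t\}}g}|\ud t\le\Gamma\int_\R\|v\Omega_t^b\eta1_{\{b\le t\}}f\|_p\,\|(v\Omega_t^b)^{-1}1_{\{b>t\}}g\|_{p'}\ud t\\
&\le\Gamma\Big(\int_{\R^N}|v\eta f|^p\int_{b(x)}^\infty(\Omega_t^b)^p\ud t\ud x\Big)^{1/p}\Big(\int_{\R^N}|g/v|^{p'}\int_{-\infty}^{b(x)}(\Omega_t^b)^{-p'}\ud t\ud x\Big)^{1/p'}\\
&\le\Gamma\delta^{-1}\|v\eta\nu f\|_p\|g/v\|_{p'}.
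\end{align*}
After the change of variables $t\mapsto-t$ the second term is $\ave{S(1_{\{-b<t\}}f),1_{\{-b\ge t\}}g}$. It satisfies the same estimate, now with the weights $\Omega_t^{-b}$. The claim follows by taking the supremum over $g\in\calF$ with $\|g/v\|_{p'}\le1$.
\end{proof}

\subsection{The one-weight estimates are sufficient}
Assume (1) of Theorem \ref{thm:main}. Let $(r,s)=(p,p')$, $v=\lambda^{1/p}$ and $K=\Lambda^{1/p}$, so that $[v],[v\nu]\le K$. Let $b$ be real with $\|b\|_{\bmo(\nu)}\le\delta=c_0K^{-a}$. Lemma \ref{lem:Omega}, applied to $b$ and $-b$, shows that \eqref{eq:stephyp} holds with $S=T$, $\eta=1$ and $\Gamma=\phi(48^p\Lambda)$. Hence
$$
\|[b,T]\|_{L^p(\mu)\to L^p(\lambda)}\le2\delta^{-1}\phi(48^p\Lambda).
$$
Scaling $b$, and splitting a complex symbol into its real and imaginary parts, we get (2).

\subsection{The one-weight estimates are necessary}\label{ss:nec}
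Assume (2), and let $w\in A_p$. Choose $\mu=w$, $\lambda=1$ and $b=\nu=w^{1/p}$. Clearly $\|\nu\|_{\bmo(\nu)}\le2$. For $f\in\calF$ we get
\begin{equation}\label{eq:nec}
\|Tf\|_{L^p(w)}=\|\nu Tf\|_p\le\|[\nu,T]f\|_p+\|T(\nu f)\|_p\lesssim_{[w]_{A_p}}\|f\|_{L^p(w)},
\end{equation}
where we also used the unweighted boundedness of $T$. If $f\in L^\infty_c$, then $T(1_{\{\nu\le j\}}f)\to Tf$ in $L^p$ as $j\to\infty$, and so a.e. along a subsequence. Fatou's lemma extends \eqref{eq:nec} to $f$, and (1) follows.

\section{Iterated commutators}\label{sec:iter}
The function $\Omega_t^b$ does not depend on $v$. Thus Lemma \ref{lem:Omega} can be applied to several weights at the same time, and this makes a plain induction possible. For $A\subset\{1,\dots,k\}$ write $\nu_A=\prod_{i\in A}\nu_i$, with $\nu_\emptyset=1$.

\begin{thm}\label{thm:iter}
Let $\calB$ be a divisible basis, $1<p<\infty$, $p\le r<\infty$, $p'\le s<\infty$ and $a=\max(r,s)$. Let $T$ be a linear operator and $\psi$ an increasing function such that
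$$
\|wTf\|_p\le\psi([w]_{r,s})\|wf\|_p,\qquad f\in L^\infty_c,
$$
whenever $[w]_{r,s}<\infty$. Let $v,\nu_1,\dots,\nu_k$ be weights with $[v\nu_A]_{r,s}\le K$ for all $A\subset\{1,\dots,k\}$. Then for $b_i\in\bmo(\nu_i)$ and $f\in\calF$ we have
$$
\|v[b_k,\cdots[b_1,T]\cdots]f\|_p\le C K^{2ka}\psi(48^kK)\prod_{i=1}^k\|b_i\|_{\bmo(\nu_i)}\,\|v\nu_1\cdots\nu_kf\|_p,
$$
where $C=C(k,r,s,n_0)$.
\end{thm}
\begin{proof}
The choice $w=1$ shows that $T$ is bounded on $L^p$. Define
$$
\psi_0=\psi,\qquad\psi_k(K)=4c_0^{-2}K^{2a}\psi_{k-1}(48K).
$$
We prove the estimate by induction on $k$, with $\psi_k(K)$ in place of $CK^{2ka}\psi(48^kK)$. The case $k=0$ is the assumption.

Let $k\ge1$, $S=[b_{k-1},\cdots[b_1,T]\cdots]$ and $\eta=\nu_1\cdots\nu_{k-1}$. Suppose first that $b=b_k$ is real. If $\|b\|_{\bmo(\nu_k)}=0$, then $b$ is constant and there is nothing to prove. Otherwise we may normalise $\|b\|_{\bmo(\nu_k)}=\delta=c_0K^{-a}$. Let $\Omega$ be any of the functions $\Omega_t^{\pm b}$, formed with $\nu=\nu_k$.

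For $A\subset\{1,\dots,k-1\}$ we have $[v\nu_A]\le K$ and $[v\nu_A\nu_k]\le K$. Lemma \ref{lem:Omega}, with $v\nu_A$ in place of $v$, gives $[v\Omega\nu_A]\le48K$. We can therefore apply the induction hypothesis with $v\Omega$ in place of $v$. This gives \eqref{eq:stephyp} with
$$
\Gamma=\psi_{k-1}(48K)\prod_{i=1}^{k-1}\|b_i\|_{\bmo(\nu_i)}.
$$
Proposition \ref{prop:step} now yields
$$
\|v[b,S]f\|_p\le2\Gamma\delta^{-2}\|b\|_{\bmo(\nu_k)}\|v\nu_1\cdots\nu_kf\|_p.
$$
Splitting a complex $b_k$ into its real and imaginary parts costs a factor $2$. This completes the induction.
\end{proof}

To get (3) of Theorem \ref{thm:main} from (1), choose $(r,s)=(p,p')$, $\psi(K)=\phi(K^p)$, $v=\lambda^{1/p}$ and $\nu_i=\nu^{\theta_i}$. Then $v\nu_A=(\lambda^{1/p})^{1-\theta}(\mu^{1/p})^\theta$ with $\theta=\sum_{i\in A}\theta_i\in[0,1]$. By \eqref{eq:geom} we can take $K=\Lambda^{1/p}$. Since $a/p=\max(1,\frac1{p-1})$, we obtain (3) with the constant \eqref{eq:const}. As (2) is a special case of (3), we have proved the equivalence of (1), (2) and (3) for every divisible basis.

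\section{Matrix weights}\label{sec:matrix}
In this section $\calB$ is a divisible Muckenhoupt basis. We assume (1) of Theorem \ref{thm:main} and fix $V\colon\R^N\to\GL_d(\C)$ with $[V]_p<\infty$. Our goal is
\begin{equation}\label{eq:goal}
\|VTh\|_p\lesssim\|Vh\|_p,\qquad h\in L^\infty_c(\R^N;\C^d).
\end{equation}
Here and in the appendix the implicit constants may depend on $d$ and on an upper bound for $[V]_p$.

We will use one case of Rubio de Francia's extrapolation theorem. We recall its proof; see \cite{CMPbook} for the general theory.

\begin{lem}\label{lem:extra}
Let $1<q<p$, $\alpha,\beta\in A_1$ and $\omega=\alpha\beta^{1-q}$. Then for $f\in L^\infty_c$ we have
$$\|Tf\|_{L^q(\omega)}\lesssim_{q,[\alpha]_{A_1},[\beta]_{A_1}}\|f\|_{L^q(\omega)}.$$
\end{lem}
\begin{proof}
By \eqref{eq:factor} the norm $m_0$ of $M$ on $L^q(\omega)$ is under control. For $f\ne0$ let $H=\sum_{l\ge0}(2m_0)^{-l}M^lf$, where $M^0f=|f|$. Then $H>0$, $H\ge|f|$, $\|H\|_{L^q(\omega)}\le2\|f\|_{L^q(\omega)}$ and $[H]_{A_1}\le2m_0$. With $\theta=(q-1)/(p-1)$ we have $\omega H^{q-p}=\alpha(\beta^\theta H^{1-\theta})^{1-p}$. By H\"older's inequality and \eqref{eq:factor} the $A_p$ constant of this weight is under control. Hence (1) gives
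$$
\int|Tf|^q\omega\le\Big(\int|Tf|^pH^{q-p}\omega\Big)^{q/p}\Big(\int H^q\omega\Big)^{1-q/p}\lesssim\int H^q\omega.\qedhere
$$
\end{proof}

\subsection{A net of matrices}
For $A,A'\in\GL_d(\C)$ let
$$
\rho(A,A')=\max(\|AA'^{-1}\|,\|A'A^{-1}\|)\ge1.
$$
This is symmetric and submultiplicative: $\rho(A,A'')\le\rho(A,A')\rho(A',A'')$. Fix a maximal set $\{A_j\}\subset\GL_d(\C)$ with $\rho(A_i,A_j)\ge2$ for $i\ne j$. By maximality, every $A$ satisfies $\rho(A,A_j)<2$ for some $j$.

\begin{lem}\label{lem:net}
For all $A\in\GL_d(\C)$ and $t\ge1$ we have $\#\{j\colon\rho(A,A_j)\le t\}\le(3t^2)^{2d^2}$. In particular, the net is countable, and with $D=4d^2+1$ we have
\begin{equation}\label{eq:netsum}
\sup_A\sum_j\rho(A,A_j)^{-D}\lesssim1.
\end{equation}
\end{lem}
\begin{proof}
For the indices in question the matrices $X_j=A_jA^{-1}$ satisfy $\|X_j\|,\|X_j^{-1}\|\le t$. If $\|X_i-X_j\|<1/t$, then
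$$
\|A_iA_j^{-1}\|=\|I+(X_i-X_j)X_j^{-1}\|<2,
$$
and similarly $\|A_jA_i^{-1}\|<2$. This forces $i=j$. Thus the $X_j$ are $1/t$-separated points in a ball of radius $t$ in a normed space of real dimension $2d^2$. Comparing volumes, there are at most $(1+2t^2)^{2d^2}$ of them. Summing over the ranges $2^l\le\rho(A,A_j)<2^{l+1}$, $l\ge0$, gives \eqref{eq:netsum}.
\end{proof}

\subsection{Reducing matrices and maximal functions}
We use the standard reducing matrices, see \cite{Go}. For $R\in\calB$ the function $e\mapsto\ave{|(V^{-1})^*e|}_{p',R}$ is a norm on $\C^d$. By John's theorem it is comparable to $|(A_R^{-1})^*e|$ for some $A_R\in\GL_d(\C)$, with constants depending only on $d$. Applying this to the columns of $X^*$ shows that $\ave{\|XV^{-1}\|}_{p',R}$ is comparable to $\|XA_R^{-1}\|$ for every matrix $X$. The choices $X=V(x)$ and $X=A_R$ give
\begin{equation}\label{eq:reducing}
\ave{\|VA_R^{-1}\|}_{p,R}\lesssim1,\qquad\ave{\|A_RV^{-1}\|}_{p',R}\lesssim1,\qquad\ave{\rho(V,A_R)}_R\lesssim1,
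\end{equation}
where the third estimate follows from the first two.

Both $\xi(x)=\|V(x)A_R^{-1}\|$ and $\xi(x)=\|A_RV(x)^{-1}\|^{-1}$ satisfy $\xi(x)/\xi(y)\le\|V(x)V(y)^{-1}\|$, and so $[\xi]_{p,p'}\le[V]_p$. By \eqref{eq:RH} there is $\eps\in(0,1]$, with $\eps\gtrsim1$ and independent of $R$, such that the first two estimates in \eqref{eq:reducing} hold with the exponents $p(1+\eps)$ and $p'(1+\eps)$. Define
$$
\tau=\frac\eps{4\max(p,p')},\qquad\kappa(A,A')=\|AA'^{-1}\|\,\rho(A,A')^\tau.
$$
The function $\kappa$ is submultiplicative, and $\kappa\le\rho^{1+\tau}$. Let $1/p_1=1/(p(1+\eps))+\tau$ and $1/p_2=1/(p'(1+\eps))+\tau$. Then $p_1>p$ and $p_2>p'$, and H\"older's inequality gives
\begin{equation}\label{eq:kappa}
\ave{\kappa(V,A_R)}_{p_1,R}\lesssim1,\qquad\ave{\kappa(A_R,V)}_{p_2,R}\lesssim1,\qquad R\in\calB.
\end{equation}

We introduce the maximal functions
\begin{align*}
M_1f(z)&=\sup_{R\ni z}\fint_R\kappa(V(z),V(y))|f(y)|\ud y,\\
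M_2g(z)&=\sup_{R\ni z}\fint_R\kappa(V(x),V(z))|g(x)|\ud x.
\end{align*}

\begin{prop}\label{prop:max}
We have $\|M_1f\|_p\lesssim\|f\|_p$ and $\|M_2g\|_{p'}\lesssim\|g\|_{p'}$.
\end{prop}
The proof is in Appendix \ref{app}.

\subsection{The matrix-weighted estimate}
We now prove \eqref{eq:goal}. Fix $h\ne0$ and a non-zero $g\in L^{p'}$, $g\ge0$. Let $f=|Vh|$, which is in $L^p$ by \eqref{eq:reducing}. Let $m_1$ and $m_2$ be the norms of $M_1$ and $M_2$ in Proposition \ref{prop:max}, and set
$$
F=\sum_{l\ge0}(2m_1)^{-l}M_1^lf,\qquad G=\sum_{l\ge0}(2m_2)^{-l}M_2^lg.
$$
These functions are positive, and they satisfy
$$
F\ge f,\quad G\ge g,\quad M_1F\lesssim F,\quad M_2G\lesssim G,\quad\int FG\le4\|f\|_p\|g\|_{p'}.
$$

Write $\rho_j(x)=\rho(V(x),A_j)$ and $w_j(x)=\kappa(V(x),A_j)$. By submultiplicativity,
$$
w_j(x)\le\kappa(V(x),V(z))w_j(z),\qquad\frac1{w_j(y)}\le\frac{\kappa(V(z),V(y))}{w_j(z)}.
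$$
It follows that
$$
M(w_jG)\le w_jM_2G\lesssim w_jG,\qquad M(F/w_j)\le M_1F/w_j\lesssim F/w_j.
$$
Thus $w_jG$ and $F/w_j$ are $A_1$ weights, uniformly in $j$. Choose $q\in(1,p)$ so close to $1$ that $\tau q'\ge D$, and let
$$
\omega_j=(w_jG)(F/w_j)^{1-q}=w_j^qGF^{1-q}.
$$
By Lemma \ref{lem:extra}, $T$ is bounded on $L^q(\omega_j)$ uniformly in $j$.

Partition $\R^N$ into measurable sets $E_j\subset\{\rho_j<2\}$, and let $h_j=A_j1_{E_j}h\in L^\infty_c$. Then
\begin{equation}\label{eq:pieces}
|h_j|\le2\cdot1_{E_j}f,\qquad w_j\le2^{1+\tau}\ \text{ on }E_j.
\end{equation}
We have $h=\sum_jA_j^{-1}h_j$ with convergence in $L^p$. Since $T$ is bounded on $L^p$ and commutes with constant matrices, we get almost everywhere that
$$
|VTh|\le\sum_j\|VA_j^{-1}\||Th_j|=\sum_j\rho_j^{-\tau}w_j|Th_j|.
$$
Notice that $w_jG=\omega_j^{1/q}(FG)^{1/q'}$. H\"older's inequality in $(j,x)$ gives
$$
\int|VTh|g\le\Big(\sum_j\int|Th_j|^q\omega_j\Big)^{1/q}\Big(\int\sum_j\rho_j^{-\tau q'}FG\Big)^{1/q'}.
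$$
By \eqref{eq:netsum} the last integral is $\lesssim\int FG$. By \eqref{eq:pieces} and $f\le F$ we have
$$
\sum_j\int|Th_j|^q\omega_j\lesssim\sum_j\int|h_j|^q\omega_j\lesssim\sum_j\int_{E_j}f^qGF^{1-q}\le\int FG.
$$
Altogether $\int|VTh|g\lesssim\|Vh\|_p\|g\|_{p'}$. This proves \eqref{eq:goal}, and so (1) implies (4).

\subsection{Matrix symbols}
The step from (4) to (5) is the block matrix argument of Isralowitz--Pott--Treil \cite{IPT}. By scaling we may assume that $\|B\|_{\bmo(U,W)}\le1$. Let
$$
V=\begin{pmatrix}W^{1/p}&W^{1/p}B\\0&U^{1/p}\end{pmatrix}.
$$
The non-zero blocks of $V(x)V(y)^{-1}$ are $W(x)^{1/p}W(y)^{-1/p}$, $U(x)^{1/p}U(y)^{-1/p}$ and $W(x)^{1/p}(B(x)-B(y))U(y)^{-1/p}$. Hence $[V]_p\le[W]_{A_p}^{1/p}+[U]_{A_p}^{1/p}+1$. For a $\C^d$-valued $f$ with components in $\calF$, let $h=(-Bf,f)$. Then
$$
Vh=(0,U^{1/p}f),\qquad VTh=(W^{1/p}[B,T]f,\,U^{1/p}Tf).
$$
Thus (4) in dimension $2d$ gives (5).

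Finally, assume (5) and let $w\in A_p$. Take $d=1$, $U=w$, $W=1$ and $B=w^{1/p}$. Then $\|B\|_{\bmo(U,W)}\le[w]_{A_p}^{1/p}+1$, and (1) follows as in Section \ref{ss:nec}. Once Proposition \ref{prop:max} is proved, the proof of Theorem \ref{thm:main} is complete.

\appendix
\section{Boundedness of the matrix-weighted maximal functions}\label{app}
We keep the notation of Section \ref{sec:matrix}. The operator $T$ plays no role here. Since $\|AA'^{-1}\|\le\kappa(A,A')$, Proposition \ref{prop:max} includes the $L^p$ boundedness of the Christ--Goldberg maximal function of $\calB$.

\begin{proof}[Proof of Proposition \ref{prop:max}]
We begin with $M_1$. For all $j$, $R$, $x$ and $y$ submultiplicativity gives
$$
\frac{w_j(x)}{w_j(y)}\le\kappa(V(x),A_R)\kappa(A_R,V(y)).
$$
By \eqref{eq:kappa} we have $[w_j]_{p,p'}\lesssim1$. As $\calB$ is a Muckenhoupt basis, we get
\begin{equation}\label{eq:Mj}
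\|w_jM\varphi\|_p\lesssim\|w_j\varphi\|_p
\end{equation}
for all functions $\varphi$, uniformly in $j$.

By \eqref{eq:reducing} and Chebyshev's inequality there is $L\lesssim1$ such that for every $R$ we have $\rho(V,A_R)\le L/2$ on at least half of $R$. Let $Y_j=\{\rho_j\le L\}$. Then $w_j\le L^{1+\tau}$ on $Y_j$, and $\sum_j1_{Y_j}\lesssim1$ by Lemma \ref{lem:net}. Let $p_0=p_2'<p$ and $H=(M|f|^{p_0})^{1/p_0}$, so that $\|H\|_p\lesssim\|f\|_p$.

Fix $R$ and $z\in R$, and choose $j$ with $\rho(A_R,A_j)<2$. By H\"older's inequality and \eqref{eq:kappa},
\begin{align*}
\fint_R\kappa(V(z),V(y))|f(y)|\ud y&\le\kappa(V(z),A_R)\fint_R\kappa(A_R,V(y))|f(y)|\ud y\\
&\lesssim w_j(z)\ave f_{p_0,R}.
\end{align*}
We have $H\ge\ave f_{p_0,R}$ on $R$, and $|R\cap Y_j|\ge|R|/2$. Therefore
$$
\ave f_{p_0,R}\le2\ave{1_{Y_j}H}_R\le2M(1_{Y_j}H)(z).
$$
We have shown that $M_1f\lesssim\sup_jw_jM(1_{Y_j}H)$. Dominating the supremum by the $\ell^p$ sum and using \eqref{eq:Mj}, we conclude that
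$$
\|M_1f\|_p^p\lesssim\sum_j\|w_jM(1_{Y_j}H)\|_p^p\lesssim\sum_j\int_{Y_j}H^p\lesssim\|f\|_p^p.
$$

About $\kappa$ we used only submultiplicativity, the bound $\kappa\le\rho^{1+\tau}$ and \eqref{eq:kappa}. The function $(A,A')\mapsto\kappa(A',A)$ has the same properties with $(p,p_1,p_2)$ replaced by $(p',p_2,p_1)$. The same proof therefore gives the estimate for $M_2$.
\end{proof}

\end{document}
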